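# Elliptic stochastic quantization of sinh-Gordon and affine Toda theories up to the critical charge, with or without mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barashkov and De Vecchi solved the elliptic stochastic quantization equation of the sinh-Gordon model for $m>0$ and $\beta^2<4\pi$. We solve it for all $m\ge0$ and $\beta^2\le 8\pi$, with uniqueness under no growth condition, and prove dimensional reduction. The resulting field theory is non-Gaussian, independent of boundary conditions, satisfies the Osterwalder–Schrader axioms and has a mass gap. This includes the massless model at the self-dual point. The proof also covers the Bullough–Dodd and affine Toda models. We show that $8\pi$ is the exact solvability threshold for the Wick-ordered equation.

## 1. Introduction

Write $y=(x,z)\in\mathbb R^2\times\mathbb R^2$. Let $\xi$ be an $\mathbb R^n$-valued white noise on $\mathbb R^4$ whose components are independent with covariance $4\pi\delta$. We study
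$$(m^2-\Delta)\phi+\sum_j\lambda_j a_j :\!e^{a_j\cdot\phi}\!:\;=\xi, \tag{1}$$
with finitely many distinct charges $a_j\in\mathbb R^n\setminus\{0\}$ and weights $\lambda_j>0$. Parisi–Sourlas dimensional reduction predicts that each slice $\phi(x,\cdot)$ is the Euclidean field with action
$$\int_{\mathbb R^2}\Big(\tfrac12|\nabla\varphi|^2+\tfrac{m^2}2|\varphi|^2+\sum_j\lambda_j:\!e^{a_j\cdot\varphi}\!:\Big)dz .$$
Except in Theorem C we assume
$$m\ge 0,\qquad |a_j|^2\le 8\pi,\qquad \max_j a_j\cdot t>0\ \text{ for all }t\in\mathbb R^n\setminus\{0\}. \tag{H}$$
The sinh-Gordon model has $n=1$ and charges $\pm\beta$. The Bullough–Dodd model has charges $\beta,-\beta/2$. In an affine Toda model the charges are $\beta$ times the simple roots and the lowest root of a simple Lie algebra.

### 1.1 Previous results

* **The elliptic equation.** Barashkov and De Vecchi [BDV] treat sinh-Gordon for $m>0$ and $\beta^2<4\pi$; their parameter is $\alpha=\sqrt{4\pi}\,\beta$. They prove existence, uniqueness among solutions of polynomial growth, dimensional reduction and the Osterwalder–Schrader (OS) axioms. A single exponential with $m>0$ is treated in [ADG2] for $\beta^2<4(8-4\sqrt3)\pi\approx4.29\pi$.
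* **The massless measure.** Abdelghani, Bauerschmidt, Bodineau and Dagallier [ABBD] construct the massless sinh-Gordon measure on $\mathbb R^2$, with the OS axioms and a mass gap, for $\beta^2<4\pi$. They use a log-Sobolev inequality and scalar correlation inequalities. They expect, but do not prove, uniqueness and an extension to $\beta^2<8\pi$. That range is known for the hierarchical model [ABHZ]. See also [GGV] for the cylinder and [BOW] for the free energy.
* **The parabolic equation** is a different problem; see [HKK, KN, LD].

### 1.2 Definitions

Fix a radial mollifier $\varrho\in C_c^\infty(\mathbb R^2)$ and write $\varphi_\varepsilon=\varrho_\varepsilon*\varphi$. The renormalized exponential of a planar field is
$$M_a[\varphi]=\lim_{\varepsilon\to0}c_\varepsilon\, e^{a\cdot\varphi_\varepsilon(z)}dz,\qquad c_\varepsilon=\begin{cases}\varepsilon^{|a|^2/4\pi},&|a|^2<8\pi,\\ \varepsilon^2\sqrt{\log(1/\varepsilon)},&|a|^2=8\pi.\end{cases} \tag{2}$$

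Let $G_m$ be the Green function of $m^2-\Delta$ on $\mathbb R^4$. Put $G=\chi G_m$, where $\chi$ is smooth, radial, equal to $1$ near $0$ and supported in the unit ball. Set $W=G*\xi$. Then $(m^2-\Delta)W=\xi-F$ with $F$ a smooth Gaussian field. Both $W$ and $F$ depend only on the noise within distance $1$. Define
$$\mu_{j,x}=\lambda_jM_{a_j}[W(x,\cdot)],\qquad \mu_j(dx\,dz)=dx\,\mu_{j,x}(dz).$$
We show in Section 2 that $\mu_j$ charges no polar set. So $H^1$ functions, always taken quasi-continuous, are defined $\mu_j$-almost everywhere.

**Definition.** The field $\phi=W+v$ *solves* (1) in an open set $O\subset\mathbb R^4$ if $v\in H^1_{\rm loc}(O)$, $e^{a_j\cdot v}\in L^1_{\rm loc}(O,\mu_j)$ for all $j$, and
$$(m^2-\Delta)v+\sum_j a_je^{a_j\cdot v}\mu_j=F\quad\text{in }\mathcal D'(O). \tag{3}$$

Changing $\chi$, or taking $\chi=1$ when $m>0$, changes $W$ by a smooth function and does not change this notion. For $|a_j|^2<8\pi$, $\mu_j$ is a constant multiple of the four-dimensional Wick exponential, by uniqueness of subcritical chaos [Sh]. Thus the solutions of [BDV] are solutions in this sense.

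For a bounded open set $D\subset\mathbb R^2$, let $\gamma_D$ be the law of the $n$-component Dirichlet free field of mass $m$. Let $\gamma_D^g$ be its translate by $g\in C^\infty(D;\mathbb R^n)$. Call $g$ *admissible* if $\sum_jM_{a_j}[\varphi](D)<\infty$ for $\gamma_D^g$-almost every $\varphi$. Every bounded $g$ is admissible (Section 3). For admissible $g$ put
$$\nu_D^g(d\varphi)\propto\exp\Big(-\sum_j\lambda_jM_{a_j}[\varphi](D)\Big)\gamma^g_D(d\varphi).$$
When $(m^2-\Delta)g=0$, this is the finite-volume measure with boundary condition $g$.

Write $Q_R(p)=p+(-R,R)^4$ and $Q_R=Q_R(0)$. Put $\|f\|_*=\sum_S\|f\|_{L^2(S)}$, summed over the unit lattice squares of $\mathbb R^2$. Constants $C,c>0$ depend only on the model, $\varrho$ and $\chi$.

### 1.3 Results

**Theorem A.** Assume (H). Almost surely, (1) has exactly one solution $\phi=W+v$ on $\mathbb R^4$, with no condition at infinity. Its nonlinear term is the renormalized exponential of $\phi$ itself:
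$$e^{a_j\cdot v}\mu_j=\lambda_j\,dx\,M_{a_j}[\phi(x,\cdot)](dz). \tag{4}$$
Moreover, for $R\ge6$ there is a random variable $\Theta_R$ with $\mathbb E\Theta_R\le Ce^{-cR}$ such that, almost surely, any two solutions in $Q_R$ differ by at most $\Theta_R$ in $L^\infty(Q_1)$.

**Theorem B.** Assume (H). The slices $\phi(x,\cdot)$ have a version that is mean-square continuous in $x$. They have a common law $\nu$ on $\mathcal S'(\mathbb R^2;\mathbb R^n)$ with the following properties.

1. $\nu$ is the infinite-volume limit, uniformly in the boundary condition. If $g$ is admissible, $(m^2-\Delta)g=0$ in $D$, $f\in C_c^\infty(D)$ and $d=\operatorname{dist}(\operatorname{supp}f,D^c)\ge12$, then
$$\Big|\int e^{i\varphi(f)}d\nu-\int e^{i\varphi(f)}d\nu_D^g\Big|\le C\|f\|_{L^1}e^{-cd}.$$
2. For $f\in\mathcal S$, $\ \log\int e^{\varphi(f)}d\nu\le C\|f\|_*\log(2+\|f\|_*)$. The measure $\nu$ is not Gaussian.
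3. $\nu$ satisfies the OS axioms as listed in [BDV, Appendix A], with exponential clustering. Its Hamiltonian has a unique vacuum and a mass gap.

The four-dimensional Wick exponential is nontrivial for all $|a|^2<16\pi$, so one might hope to go further with it. This is impossible in $H^1_{\rm loc}$.

**Theorem C.** Suppose $|a_j|^2<16\pi$ for all $j$ and $|a_1|^2\ge8\pi$. Replace each $\mu_j$ in (3) by the four-dimensional Wick exponential $\lambda_j:\!e^{a_j\cdot W}\!:$. Then almost surely (3) has no $H^1_{\rm loc}$ solution in any nonempty open set, whichever finite Borel representative of $v$ is used.

So the Wick-ordered sinh-Gordon equation is solvable in this class exactly when $\beta^2<8\pi$. At $\beta^2=8\pi$ the logarithmic factor in (2) restores solvability.

Compared with [BDV], we double the range of $\beta^2$, include the endpoint, allow $m=0$ and remove the growth condition. Compared with [ABBD], we obtain the massless theory and its gap for $4\pi\le\beta^2\le8\pi$, independence of boundary conditions, and multicomponent models. We do not prove a log-Sobolev inequality.

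### 1.4 Method

Section 3 proves dimensional reduction for general convex interactions through an exact variational formula for the free energy. The formula is an elliptic analogue of the Boué–Dupuis formula, set in the stationary Sobolev space of stochastic homogenization. Section 4 proves a local bound independent of boundary data, in the spirit of Keller, Osserman and Brezis [Br]; it builds on the energy method of [BDV]. Section 5 turns this bound into exponential loss of memory. Deducing correlation decay by resampling the noise follows [GHR].

## 2. Preliminaries

All $\sigma$-algebras are completed. Hence infima and suprema over Sobolev spaces of jointly Borel functions are measurable.

### 2.1 Capacity

A set is *polar* if it has zero $H^1$-capacity, and "q.e." means outside a polar set. A $\sigma$-finite Borel measure is *diffuse* if it vanishes on polar sets. We use the following standard facts; see [FOT, Ch. 2].

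* Convergence in $H^1$ implies q.e. convergence of a subsequence.
* An a.e. inequality between quasi-continuous functions holds q.e.
* The potential of a finite measure is finite q.e.
* A measure of finite energy is diffuse, and integration against it is continuous on $H^1$.

By Fubini, the capacity of an open subset of $\mathbb R^4$ dominates the integral of the capacities of its slices. So almost every slice of a polar set is polar, and almost every slice of a quasi-continuous function is quasi-continuous.

**Lemma 1.** Let $\mu$ be a diffuse measure on an open cube $Q$.

(a) Up to a $\mu$-null set, $Q$ is a countable union of Borel sets $B$ with $\mu(B)<\infty$ and $\int_B|h|\,d\mu\le C_B\|h\|_{H^1(Q)}$ for all $h$.

(b) If $h_k\rightharpoonup h$ in $H^1(Q)$, then a subsequence converges $\mu$-a.e.

*Proof.* We may assume that $\mu$ is finite with compact support. Its potential $(1-\Delta)^{-1}\mu$ is finite $\mu$-a.e. The restriction of $\mu$ to $B=\{(1-\Delta)^{-1}\mu\le N\}$ has finite energy, which gives (a). In (b), Rellich's theorem gives $|h_k-h|\rightharpoonup0$ in $H^1(Q)$. Hence $\int_B|h_k-h|\,d\mu\to0$ for each such $B$. ∎

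### 2.2 Two cited results

**(F1) Planar chaos.** For the planar free field of mass one and $|a|^2\le8\pi$, the limit (2) exists in probability in the vague topology. Almost surely it is a diffuse Radon measure with full support.

For $|a|^2<8\pi$ see [Be] and [GRV, Lemma 1.5]. For $|a|^2=8\pi$, convergence and identification with the derivative martingale are in [DRSV, Po], and diffuseness is in [RV, §4.2].

**(F2) Finite-dimensional reduction** ([ADG1, Theorem 3 of the arXiv version], rescaled). Let $\omega>0$. Let $U:\mathbb R^N\to[0,\infty)$ be smooth and convex, with $U$ and its first two derivatives growing at most exponentially. Let $\zeta$ be an $\mathbb R^N$-valued white noise on $\mathbb R^2$ of covariance $4\pi\delta$. Then
$$(\omega-\Delta)\Phi+\nabla U(\Phi)=\zeta$$
has a unique solution in an exponentially weighted space containing all continuous functions of polynomial growth. The density of $\Phi(0)$ is proportional to $\exp(-\omega|t|^2/2-U(t))$.

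### 2.3 The measures $\mu_j$

Write $G=G_0+q$, where $G_0=(4\pi^2|y|^2)^{-1}$. The function $q$ has at most a logarithmic singularity at $0$, and $\nabla q\in L^2(\mathbb R^4)$. Likewise $G-G_1\in H^1(\mathbb R^4)$, so $W-G_1*\xi$ is a continuous field. The slices of $G_1*\xi$ are planar free fields of mass one, because
$$4\pi\int_{\mathbb R^2}\frac{dp}{(2\pi)^2(\omega+|p|^2)^2}=\frac1\omega . \tag{5}$$
Hence (F1) holds for $W(x,\cdot)$. By Section 2.1, almost surely each $\mu_j$ is $\sigma$-finite, diffuse and positive on nonempty open sets. We never assume that $\mu_j$ is locally finite.

Fix a sequence $\varepsilon_k\to0$ along which (2) converges almost surely for $W(0,\cdot)$. For an arbitrary distribution $\varphi$, define $M_a[\varphi]$ as the limit along this sequence if that limit exists and is diffuse, and as $0$ otherwise. This is a Borel map, since diffuseness means that local potentials are finite almost everywhere. For every $\varphi$ and every continuous $h$,
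$$M_a[\varphi+h]=e^{a\cdot h}M_a[\varphi]. \tag{6}$$

**Lemma 2.** Let $\Psi$ be a measurable $[0,\infty]$-valued function of a standard Gaussian sequence. Suppose $\Psi(t+s)\le\Psi(t)+L|s|_{\ell^2}$ for all finitely supported $s$, and $\mathbb P(\Psi<\infty)>0$. Then $\mathbb E\Psi^2<\infty$.

*Proof.* The conditional expectations of $\Psi\wedge R$ given finitely many coordinates are $L$-Lipschitz. The Gaussian Poincaré inequality and martingale convergence give $\operatorname{Var}(\Psi\wedge R)\le L^2$. If $\mathbb P(\Psi\le R_0)=p>0$, Chebyshev's inequality gives $\mathbb E(\Psi\wedge R)\le R_0+L/\sqrt p$. Let $R\to\infty$. ∎

## 3. Dimensional reduction for convex interactions

Fix a bounded open set $D\subset\mathbb R^2$ and write $\gamma=\gamma_D$. Let $A=m^2-\Delta$ on $L^2(D;\mathbb R^n)$ with Dirichlet conditions. Let $e_k$ be an orthonormal eigenbasis, with eigenvalues $0<\omega_1\le\omega_2\le\cdots$. Put $H=H^1_0(D;\mathbb R^n)$ with $|h|_H^2=\langle h,Ah\rangle$. Let $P_N$ be the projection onto $H_N=\operatorname{span}(e_1,\dots,e_N)$.

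The components $\xi_k=\langle\xi,e_k\rangle$ are independent white noises in $x$. Let $\mathcal F_N=\sigma(\xi_k:k\le N)$ for $N\le\infty$, and set
$$X(x)=\sum_k\big((\omega_k-\Delta_x)^{-1}\xi_k\big)(x)\,e_k\in H^{-1}(D).$$
By (5), $X_0:=X(0)$ has law $\gamma$. Also $(m^2-\Delta)(X-W)=F$ in $\mathbb R^2\times D$. So $X-W$ is a smooth Gaussian field there, and (F1) holds for $\gamma$.

Let $\tau_x$ translate the noise in the $x$ variable. For a random variable $u$ write $u(x)=u\circ\tau_x$. Let $\mathcal H$ consist of those $u\in L^2(\Omega,\mathcal F_\infty;H)$ for which $x\mapsto u(x)$ is differentiable in $L^2(\Omega\times D)$. It is a Hilbert space with norm
$$\|u\|^2=\mathbb E\big[\,|u|_H^2+\|\nabla_xu(0)\|_{L^2(D)}^2\big].$$
Realizations of its elements lie in $H^1_{\rm loc}(\mathbb R^2\times D)$.

Let $\mathcal H_N$ be the subspace of $\mathcal F_N$-measurable, $H_N$-valued elements. The maps $u\mapsto P_N\mathbb E[u|\mathcal F_N]$ commute with $\tau_x$ and converge strongly to the identity. Hence $\bigcup_N\mathcal H_N$ is dense in $\mathcal H$.

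A *convex interaction* is a Borel map $V:H^{-1}(D)\times H\to[0,\infty]$ such that:

* $V(\varphi,\cdot)$ is convex and lower semicontinuous;
* $V(\varphi+e,h)=V(\varphi,e+h)$ for $e\in\bigcup_NH_N$;
* $V(\varphi):=V(\varphi,0)$ is finite $\gamma$-almost surely.

No integrability is assumed. This is what allows the critical charge.

**Proposition 3.** Let $V$ be a convex interaction and $Z=\int e^{-V}d\gamma$. The functional
$$J(u)=\tfrac12\|u\|^2+\mathbb E\,V(X_0,u)$$
has a unique minimizer $u\in\mathcal H$, and
$$J(u)=-\log Z,\qquad \operatorname{Law}(X_0+u)=Z^{-1}e^{-V}\gamma. \tag{7}$$
Moreover, $V'(X_0+u)=V'(X_0,u)$ almost surely for every convex interaction $V'$.

*Proof.* We use two observations. First, if $u$ minimizes such a functional on a closed subspace, then convexity gives, for $u'$ in that subspace,
$$J(u')\ge J(u)+\tfrac12\|u'-u\|^2. \tag{8}$$

Second, let $\psi(x,z)$ be a test function and $b$ a bounded random variable. The field $\tilde\psi(x)=\int (b\circ\tau_{x'})\,\psi(x-x')\,dx'$ is stationary. For every integrable stationary field $T$,
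$$\mathbb E\langle T(0),\tilde\psi(0)\rangle=\mathbb E\Big[b\int\langle T(x),\psi(x)\rangle\,dx\Big]. \tag{9}$$
So vanishing of the derivative of $J$ in all directions $\tilde\psi$ gives the Euler–Lagrange equation almost surely, in the sense of distributions.

*Step 1: finite dimensions.* Let $U:H_N\to[0,\infty)$ be convex and Lipschitz. Let $u_t$ minimize
$$\tfrac12\|u\|^2+t\,\mathbb EU(P_NX_0+u)$$
over $\mathcal H_N$, with minimum value $e(t)$. Put $Z_t=\mathbb Ee^{-tU(P_NX_0)}$.

Suppose first that $U$ is smooth with bounded derivatives. By (9),
$$(A-\Delta_x)u_t=-t\nabla U(P_NX+u_t).$$
The right side is bounded and $u_t$ is tempered, so $u_t$ is bounded and continuous. Apply (F2) with $\omega=\omega_1$ and potential $tU(h)+\frac12\langle h,(A-\omega_1)h\rangle$. It shows that $P_NX_0+u_t$ has density $Z_t^{-1}e^{-tU}$ with respect to the law of $P_NX_0$.

The function $e$ is concave on $[0,\infty)$ and $e(0+)=0$. At $t$ it has the supergradient
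$$\mathbb EU(P_NX_0+u_t)=-\tfrac d{dt}\log Z_t .$$
Hence $e(1)=-\log Z_1$.

A general $U$ is a uniform limit of its mollifications. The minimizers converge by (8), so both conclusions persist.

*Step 2: Lipschitz interactions.* Suppose $V(\varphi,h)\le V(\varphi,h')+L|h-h'|_H$ for all arguments. By Lemma 2, $V\in L^2(\gamma)$. The function $U_N(h)=\mathbb EV(X_0-P_NX_0,h)$ is convex and Lipschitz on $H_N$.

Since $X_0-P_NX_0$ is independent of $\mathcal F_N$, the restriction of $J$ to $\mathcal H_N$ is exactly the functional of Step 1 with $U=U_N$ and $t=1$. Its minimizer $u_N$ therefore satisfies (7) with $V$ replaced by $U_N\circ P_N$ on the right-hand sides.

By martingale convergence, $U_N\circ P_N\to V$ in $L^1(\gamma)$. The functional $J$ is continuous, strictly convex and coercive on $\mathcal H$, so it has a unique minimizer $u$. Density and (8) give $J(u_N)\to J(u)$ and $u_N\to u$. This proves (7).

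*Step 3: general interactions.* Put
$$V_L(\varphi,h)=\inf_{h'\in H}\big(V(\varphi,h')+L|h-h'|_H\big).$$
Step 2 applies to $V_L$. By lower semicontinuity, $V_L\uparrow V$ pointwise. With the obvious notation, $J_L(u_L)=-\log Z_L\uparrow-\log Z<\infty$. For $L'>L$, (8) gives
$$\tfrac12\|u_{L'}-u_L\|^2\le J_L(u_{L'})-J_L(u_L)\le \log Z_L-\log Z_{L'} .$$
So $u_L$ converges to some $u$, and $J_L(u)=\lim_{L'}J_L(u_{L'})\le-\log Z$. Monotone convergence gives $J(u)\le-\log Z$. Conversely, $J\ge J_L\ge-\log Z_L$ for every $L$. Thus $u$ is the minimizer, and (7) follows in the limit.

*Step 4: substitution.* By a diagonal argument, $u=\lim u^k$ with $u^k\in\bigcup_N\mathcal H_N$ and $\operatorname{Law}(X_0+u^k)\le(2/Z)\gamma$. By Lusin's theorem, $\Psi(X_0+u^k)\to\Psi(X_0+u)$ in probability for every $\gamma$-measurable, almost surely finite $\Psi$. Apply this to $\Psi=V'_L$. Since
$$V_L'(X_0+u^k)=V'_L(X_0,u^k)\to V'_L(X_0,u),$$
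we get $V_L'(X_0+u)=V'_L(X_0,u)$. Let $L\to\infty$. ∎

**Corollary 4.** Let $g$ be admissible and $f=(m^2-\Delta)g$. There is a field $\phi^{D,g}=W+v^{D,g}$ on $\mathbb R^2\times D$, stationary in $x$ jointly with $\xi$, whose slices have law $\nu_D^g$. The function $v^{D,g}$ solves (3) with right side $F+f$, and (4) holds. Every bounded $g$ is admissible.

*Proof.* By (6), diffuseness and Fatou's lemma,
$$V(\varphi,h)=\sum_j\lambda_j\int_De^{a_j\cdot(g+h)}\,dM_{a_j}[\varphi]$$
is a convex interaction. Let $u$ be the minimizer and put $\phi^{D,g}=X+g+u$. Its slices have law $\nu_D^g$ by (7). By (6),
$$e^{a_j\cdot v^{D,g}}\mu_j=\lambda_j\,dx\;e^{a_j\cdot(g+u(x))}M_{a_j}[X(x)] .$$
This measure is locally finite because $J(u)<\infty$. The variations $\tilde\psi$ are bounded, so $J$ is differentiable along them, and (9) gives the equation. Identity (4) follows from the last assertion of Proposition 3, applied to $V'(\varphi,h)=\int\eta\, e^{a_j\cdot h}dM_{a_j}[\varphi]$ with $0\le\eta\in C_c(D)$.

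It remains to show that $g=0$ is admissible. By the Markov property, the free field of a disc containing $\bar D$ restricts on $D$ to $X_0+h$, where $h$ is smooth, centered Gaussian and independent of $X_0$. Hence $\int_De^{a\cdot h}dM_a[X_0]<\infty$. By symmetry the same holds with $-h$. Adding the two bounds gives $M_a[X_0](D)<\infty$. ∎

In particular, the random variable
$$\mathcal E=\inf_{\psi\in H^1(Q_5)}\Big(\|\psi\|_{H^1(Q_5)}^2+\sum_j\int_{Q_5}e^{a_j\cdot\psi}d\mu_j\Big) \tag{10}$$
has finite expectation. Indeed, take $\psi=v^{D,0}=(X-W)+u$ with $D=(-6,6)^2$, and use $J(u)<\infty$ and Fernique's theorem.

## 4. A bound independent of boundary data

For an open square $S\subset\mathbb R^2$ and a diffuse measure $\sigma$, let $\bar h_S$ denote the Lebesgue average of $h$ over $S$, and put
$$Y_S(\sigma)=\sup_{h\in H^1(S)}\Big(\bar h_S-\log\int_Se^h\,d\sigma-\Lambda\|\nabla h\|_{L^2(S)}\Big)_+ .$$

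**Lemma 5.** For a large enough deterministic $\Lambda$, every square $S$ of side $r\le1$ satisfies
$$\mathbb E\,Y_S(\mu_{j,x})^2\le C\log^2(2/r).$$

*Proof.* By stationarity take $x=0$ and $S=rS_1$, where $S_1=(0,1)^2$. Write $\sigma=\mu_{j,0}$ and $Y=Y_{S_1}$. From the definition, for $\psi$ continuous or in $H^1$ respectively,
$$Y(e^\psi\sigma)\le Y(\sigma)+\sup_{S_1}|\psi|,\qquad Y(e^\psi\sigma)\le Y(\sigma)+(1+\Lambda)\|\psi\|_{H^1(S_1)}. \tag{11}$$

*The case $r=1$.* By Lemma 1(a) and the Poincaré inequality, there are almost surely a set $B\subset S_1$ with $0<\sigma(B)<\infty$ and a finite $\Lambda_0$ such that
$$\Big|\frac1{\sigma(B)}\int_Bh\,d\sigma-\bar h_{S_1}\Big|\le\Lambda_0\|\nabla h\|_{L^2(S_1)}\quad\text{for all }h.$$
If $\Lambda\ge\Lambda_0$, Jensen's inequality gives $Y(\sigma)\le|\log\sigma(B)|$. Fix $\Lambda$ so that $\mathbb P(Y(\sigma)<\infty)>0$ for every $j$.

Expand $\xi$ in an orthonormal basis of test functions. Shifting $\xi$ by a test function $\psi$ shifts $W(0,\cdot)$ by $(G*\psi)(0,\cdot)$. The trace theorem gives
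$$\|(G*\psi)(0,\cdot)\|_{H^1(\mathbb R^2)}\le C\|G*\psi\|_{H^2(\mathbb R^4)}\le C\|\psi\|_{L^2}.$$
By (6), (11) and Lemma 2, $\mathbb EY(\sigma)^2<\infty$.

*Scaling.* The field $W(r\,\cdot)$ has the law of $W+\Xi_r$, where $\Xi_r=k_r*\xi$ and
$$k_r=r^2G(r\,\cdot)-G=r^2q(r\,\cdot)-q .$$
The second expression bounds $\|\nabla k_r\|_{L^2(\mathbb R^4)}$ and $\|k_r\|_{L^2(|y|<1)}$ uniformly in $r$. The first gives $|k_r|\le C|y|^{-2}1_{|y|\le1/r}$ for $|y|\ge1$. Therefore
$$\mathbb E|\Xi_r(0)|^2\le C\log(2/r),\qquad \mathbb E|\Xi_r(y)-\Xi_r(y')|^2\le C|y-y'|^2 .$$
Dudley's bound gives $\mathbb E\sup_{S_1}|\Xi_r(0,\cdot)|^2\le C\log(2/r)$.

In both cases of (2), $c_{r\varepsilon}/c_\varepsilon\to r^{|a|^2/4\pi}$. So the pullback of $\sigma$ under $z\mapsto rz$ has the law of $r^{2+|a_j|^2/4\pi}e^{a_j\cdot\Xi_r(0,\cdot)}\sigma$. Averages and planar Dirichlet integrals are scale invariant. The first inequality in (11) now finishes the proof. ∎

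For $k\ge0$ define
$$\mathcal Y_k=4^{-k}\sum_{j}\sum_S\int_{(-4,4)^2}Y_S(\mu_{j,x})^2\,dx,$$
where $S$ runs over the dyadic squares of side $2^{-k}$ in $(-4,4)^2$. By Lemma 5, $\mathbb E\mathcal Y_k\le C(k+1)^2$.

**Proposition 6.** There is an integrable random variable $K$, depending only on the noise in $Q_6$, such that the following holds almost surely. Every solution $v$ of (3) in $Q_5$ with right side $F+f$ satisfies
$$\|v\|_{H^1(Q_3)}^2\le K+C\|f\|^2_{L^2(Q_5)}, \tag{12}$$
$$\|v\|_{L^2(Q_3)}^2\le C4^{-k}\big(K+\|f\|^2_{L^2(Q_5)}\big)+C\mathcal Y_k\qquad\text{for all }k\ge0. \tag{13}$$

*Proof.* For $t\le4$ put
$$E(t)=\int_{Q_t}|\nabla v|^2+\sum_j\int_{Q_t}e^{a_j\cdot v}d\mu_j<\infty .$$

*Step 1: coercivity.* Fix a dyadic square $S$ of side $2^{-k}$ and consider the slice $v(x,\cdot)$, for almost any $x$. By (H), $|\bar v_S|\le C\max_ja_j\cdot\bar v_S$. Take $h=a_j\cdot v(x,\cdot)$ in the definition of $Y_S$, and use $(\log_+s)^2\le s$. This gives
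$$|\bar v_S|^2\le C\Big(\int_S|\nabla_zv|^2+\sum_j\int_Se^{a_j\cdot v}d\mu_{j,x}+\sum_jY_S(\mu_{j,x})^2\Big).$$
The Poincaré inequality gives $\int_S|v|^2\le C4^{-k}\big(|\bar v_S|^2+\int_S|\nabla_zv|^2\big)$. Sum over $S$ and integrate in $x$. Whenever $t\le 4$ is a multiple of $2^{-k}$, we obtain
$$\int_{Q_t}|v|^2\le C4^{-k}E(t)+C\mathcal Y_k. \tag{14}$$

*Step 2: energy inequality.* Equation (3) may be tested against any bounded, compactly supported $H^1$ function. Indeed, its mollifications converge in $H^1$, and boundedly q.e. along a subsequence.

Let $3\le s<t\le4$. Choose $\eta\in C_c^\infty(Q_t;[0,1])$ with $\eta=1$ on $Q_s$ and $|\nabla\eta|\le C/(t-s)$. Let $\psi$ be a competitor of finite cost in (10). Put $w=v-\psi$ and $b_\ell=\min(1,\ell/|w|)$. Then $b_\ell\uparrow1$ and $b_\ell w\to w$ in $H^1_{\rm loc}$ as $\ell\to\infty$.

Test with $\eta^2b_\ell w$ and use the convexity inequality $(a\cdot w)e^{a\cdot v}\ge e^{a\cdot v}-e^{a\cdot\psi}$. Letting $\ell\to\infty$ gives
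$$\int\nabla v:\nabla(\eta^2w)+\sum_j\int\eta^2\big(e^{a_j\cdot v}-e^{a_j\cdot\psi}\big)d\mu_j\le\int\eta^2(F+f-m^2v)\cdot w .$$
Apply Young's inequality and take the infimum over $\psi$:
$$E(s)\le\frac C{(t-s)^2}\Big(\int_{Q_t}|v|^2+\mathcal R\Big),\qquad \mathcal R=\mathcal E+\|F+f\|^2_{L^2(Q_5)}. \tag{15}$$

*Step 3: iteration.* Let $t_i=4-2^{-i}$. Combine (15) for $(t_i,t_{i+1})$ with (14) for $k=i+k_0$. If the deterministic integer $k_0\ge1$ is large enough, then
$$E(t_i)\le\tfrac18E(t_{i+1})+C4^i(\mathcal Y_{i+k_0}+\mathcal R).$$
Since $E(4)<\infty$, iteration gives $E(3)\le C\big(\mathcal R+\sum_k2^{-k}\mathcal Y_k\big)$. Set
$$K=C\Big(\mathcal E+\|F\|^2_{L^2(Q_5)}+\sum_k2^{-k}\mathcal Y_k\Big)$$
with $C$ large. This variable is integrable and depends only on the noise in $Q_6$. Now (14) with $t=3$ gives (12) and (13). ∎

## 5. Exponential loss of memory

We prove the last assertion of Theorem A. Let $v,v'$ solve (3) in $Q_R$, and put $w=v-v'$.

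**Step 1: subharmonicity.** Test the difference of the two equations with $\eta\, b_\ell w$, where $\eta\ge0$ is a test function and $b_\ell=\min(1,\ell/|w|)$. Use $s(e^s-1)\ge s_+^2$ and let $\ell\to\infty$. This gives
$$\tfrac12\Delta|w|^2\ \ge\ \sigma_{w,v'}:=|\nabla w|^2dy+\sum_j(a_j\cdot w)_+^2\,e^{a_j\cdot v'}\mu_j . \tag{16}$$
In particular, $|w|^2$ is subharmonic.

**Step 2: a Poincaré inequality.** Define
$$\kappa=1\wedge\inf\big\{\sigma_{h,h'}(Q_1):\ h,h'\in H^1(Q_1),\ \|h\|_{L^2(Q_1)}=1,\ \|h'\|_{H^1(Q_1)}^2\le K\big\}.$$
This variable depends only on the noise in $Q_6$. We claim that $\kappa>0$ almost surely.

Otherwise take a sequence $(h_k,h_k')$ with $\sigma_{h_k,h'_k}(Q_1)\to0$. Then $\nabla h_k\to0$ in $L^2$. Along a subsequence, $h_k$ tends in $H^1$ to a constant $t\ne0$, and $h_k'\rightharpoonup h'$. By Lemma 1(b) we may assume that both sequences converge $\mu_j$-a.e. Fatou's lemma gives
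$$\sum_j(a_j\cdot t)_+^2\int_{Q_1}e^{a_j\cdot h'}d\mu_j=0 .$$
But some $a_j\cdot t$ is positive by (H), $h'$ is finite $\mu_j$-a.e., and $\mu_j(Q_1)>0$. This contradiction proves the claim.

By (12), applied to $v'$, we conclude that $\sigma_{w,v'}(Q_1)\ge\kappa\int_{Q_1}|w|^2$.

**Step 3: contraction.** For $y\in Q_1$ we have $Q_1\subset B(y,4)$ and $\overline{B(y,5)}\subset Q_6$. The mean value formula says that, for almost every such $y$,
$$|w(y)|^2=\frac1{|B_5|}\int_{B(y,5)}|w|^2-\int\Gamma(y'-y)\,\Delta|w|^2(dy').$$
Here $\Gamma\ge0$ is a fixed kernel, supported in $\bar B_5$ and bounded below by a positive constant on $B_4$. By (16) and Step 2, for some constant $0<c_1\le|B_5|^{-1}$,
$$|w(y)|^2\le\int_{B(y,5)}\big(|B_5|^{-1}-c_1\kappa1_{Q_1}\big)|w|^2\le\theta\,\|w\|^2_{L^\infty(Q_6)},\qquad\theta=1-16c_1\kappa\in(0,1).$$

For $p\in\mathbb Z^4$, let $\theta_p$ and $K_p$ be the translates of $\theta$ and $K$. Put $s_p=\|w\|_{L^\infty(Q_1(p))}^2$. If $Q_6(p)\subset Q_R$, then
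$$s_p\le\theta_p\max_{|p'-p|_\infty\le5}s_{p'},\qquad s_p\le CK_p. \tag{17}$$
The second bound follows from subharmonicity and (12).

**Step 4: chaining.** Let $N=\lfloor(R-6)/5\rfloor$ and suppose $s_0>0$. Iterating (17) gives a path $0=p_0,\dots,p_N$, with steps of sup-norm at most $5$, such that $s_{p_i}\le\theta_{p_i}s_{p_{i+1}}$. The values $s_{p_i}$ increase strictly, so the path is self-avoiding. Hence
$$s_0\le\Theta_R^2:=C\,\Pi_N\sum_{|p|_\infty\le5N}K_p,\qquad \Pi_N=\max\prod_{i<N}\theta_{p_i},$$
where the maximum runs over all such self-avoiding paths.

There are at most $11^{4N}$ paths. On each one, at least $N/12^4$ of the points $p_0,\dots,p_{N-1}$ lie in a single class modulo $12\mathbb Z^4$. The corresponding $\theta_p$ are independent. Thus, for $\ell\ge1$,
$$\mathbb E\,\Pi_N^\ell\le11^{4N}\big(\mathbb E\theta^\ell\big)^{N/12^4}.$$
Since $\theta<1$ almost surely, $\mathbb E\theta^\ell\to0$ as $\ell\to\infty$. Fix $\ell$ so that the right side is at most $e^{-N}$ for all $N$. Then $\mathbb E\Pi_N\le e^{-N/\ell}$. By Cauchy–Schwarz,
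$$\mathbb E\Theta_R\le C\big(e^{-N/\ell}(N+1)^4\,\mathbb EK\big)^{1/2}\le Ce^{-cR}.\qquad∎$$

## 6. Proofs of Theorems A and B

### Existence and uniqueness

Let $\Theta_R(p)$ be the translate of $\Theta_R$. Almost surely $\Theta_R(p)\to0$ along integer $R$, for every $p\in\mathbb Z^4$. So there is at most one solution on $\mathbb R^4$.

Let $v^L=v^{D,0}$ with $D=(-L,L)^2$. By Section 5, $v^L-v^{L'}\to0$ in $L^\infty_{\rm loc}$ as $L,L'\to\infty$. By (12), the sequence is bounded in $H^1_{\rm loc}$. So it has a limit $v\in H^1_{\rm loc}$.

The uniform bounds on $v-v^L$ hold q.e., hence $\mu_j$-a.e. Therefore $e^{a_j\cdot v^L}\to e^{a_j\cdot v}$ in $L^1_{\rm loc}(\mu_j)$, and $v$ solves (3).

On each compact set, the approximating measures (2) for the slices of $W+v$ and of $W+v^L$ have a ratio that tends to $1$ as $L\to\infty$, uniformly in small $\varepsilon$. So (4) passes to the limit. This proves Theorem A. ∎

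### Slices and boundary conditions

By uniqueness, $v$ is a translation covariant function of $\xi$. By (12), $\mathbb E\|v\|^2_{L^2(Q_3)}<\infty$. It follows that $v(x,\cdot)\circ\tau_{-x}$ is, for almost every $x$, one fixed element $v(0,\cdot)$ of $L^2(\Omega;L^2_{\rm loc})$. Its translates form the mean-square continuous version. Stationarity in $z$ makes $v(0,\cdot)$ tempered. Let $\nu$ be the law of $W(0,\cdot)+v(0,\cdot)$.

Suppose $\phi'$ solves (1) in $\mathbb R^2\times D$ and is stationary in $x$ jointly with $\phi$. Let $f\in C_c^\infty(D)$ with $d=\operatorname{dist}(\operatorname{supp}f,D^c)\ge12$. Average over $x\in(-1,1)^2$, cover $(-1,1)^2\times\operatorname{supp}f$ by cubes $Q_1(p)$, and apply Section 5 with $R=d/2$. This gives
$$\mathbb E|\phi(0,f)-\phi'(0,f)|\le C\|f\|_{L^1}e^{-cd}. \tag{18}$$
Taking $\phi'=\phi^{D,g}$ proves part 1 of Theorem B.

### Exponential moments and non-Gaussianity

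Let $f\in C_c^\infty$, let $D$ be a large disc, and put $g=A^{-1}f$, which is bounded. By the Cameron–Martin theorem, $\nu_D^{tg}\propto e^{t\varphi(f)}\nu_D^0$. Since $W$ is centered,
$$\frac d{dt}\log\int e^{t\varphi(f)}d\nu^0_D=\mathbb E\,v^{D,tg}(0,f).$$
Use (13) with $4^k$ comparable to $1+\|f\|_{L^2}^2$, together with stationarity in $x$. For $t\in[0,1]$ and every unit square $S$ meeting $\operatorname{supp}f$, this gives
$$\mathbb E\|v^{D,tg}(0,\cdot)\|^2_{L^2(S)}\le C\log^2(2+\|f\|_{L^2}).$$
So the derivative above is at most $C\|f\|_*\log(2+\|f\|_*)$. Integrate over $t\in[0,1]$. Then let $D\uparrow\mathbb R^2$ and extend to $f\in\mathcal S$, using Fatou's lemma both times. This proves the bound in part 2.

If $\nu$ were Gaussian, this bound applied to $tf$ with $t\to\infty$ would force every $\varphi(f)$ to have variance zero. Then $\operatorname{Var}W(0,f)=\operatorname{Var}v(0,f)$ for all $f$. Sum over an orthonormal basis of $L^2(S)$ consisting of test functions. The right-hand sum is at most $\mathbb E\|v(0,\cdot)\|^2_{L^2(S)}<\infty$. The left-hand sum is infinite, because a logarithmic covariance is not trace class. So $\nu$ is not Gaussian.

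### The axioms and the gap

*Regularity and symmetry.* Part 2 gives $\int|\varphi(f)|^kd\nu\le Ck!\,\|f\|_*^k$. Hölder's inequality yields the regularity axiom. Symmetry is automatic.

*Euclidean invariance.* The measures $\nu_D^0$ are covariant under Euclidean motions of $D$. By part 1, their limit does not depend on the exhaustion.

*Reflection positivity.* Let $D$ be a disc centered at the origin. Then $\gamma_D$ is reflection positive [GJ, §7.10]. A Radon measure charges only countably many parallel lines. By translation invariance of $W(0,\cdot)$ and (6), the chaos therefore almost surely gives no mass to the reflection line. The interaction is thus the sum of a function of the field on one half-disc and its reflection. So $\nu^0_D$ is reflection positive. This passes to $\nu$ for exponentials by part 1, and then to moments by part 2.

*Clustering.* Let $f_1,f_2\in C_c^\infty$ have supports at distance $d\ge26$. Let $O_1,O_2$ be the open $d/2$-neighbourhoods of the supports; they are disjoint. Let $\xi^{(i)}$ equal $\xi$ on $\mathbb R^2\times O_i$ and a fresh independent noise elsewhere. The corresponding solutions $\phi^{(1)},\phi^{(2)}$ are independent copies of $\phi$.

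Over the $(d/2-1)$-neighbourhood of $\operatorname{supp}f_i$, the data $W,F,\mu_j$ of $\xi^{(i)}$ and $\xi$ coincide. So (18) gives
$$\mathbb E|\phi(0,f_i)-\phi^{(i)}(0,f_i)|\le C\|f_i\|_{L^1}e^{-cd}.$$
Interpolation with part 2 makes these differences exponentially small in every $L^p$, $p<\infty$. The same coupling works for finitely many test functions in each group. Hence all Schwinger functions cluster exponentially. We also get
$$\big|\operatorname{Cov}_\nu(e^{i\varphi(f_1)},e^{i\varphi(f_2)})\big|\le C(\|f_1\|_{L^1}+\|f_2\|_{L^1})e^{-cd}. \tag{19}$$

*Mass gap.* The vectors $\Psi=e^{i\varphi(f)}$, with $f\in C_c^\infty$ supported at positive times, are total in the OS Hilbert space. Let $\Psi^\perp$ be the component orthogonal to the vacuum, and let $\mathsf H$ be the Hamiltonian. By (19), $\langle\Psi^\perp,e^{-t\mathsf H}\Psi^\perp\rangle\le C_fe^{-ct}$, with $c$ independent of $f$. So the spectral measure of every $\Psi^\perp$ is supported in $[c,\infty)$. Hence $\mathsf H\ge c$ on the orthogonal complement of the vacuum. This proves Theorem B. ∎

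## 7. Proof of Theorem C

Let $W^\varepsilon$ be a radial mollification of $W$ in all four variables. Up to a constant factor, the Wick exponential is
$$\hat\mu_j=\lim_{\varepsilon\to0}\varepsilon^{|a_j|^2/4\pi}e^{a_j\cdot W^\varepsilon}dy .$$
For $|a_j|^2<16\pi$ this is subcritical chaos and has full support. It is carried by the points where $W^\varepsilon/\log(1/\varepsilon)\to a_j/2\pi$ along dyadic $\varepsilon$ [Be]. So the measures $\hat\mu_j$ are mutually singular.

We show that $\hat\mu_1$ is carried by a polar set. The role of this threshold for capacity was noted in [DHKS, BG]; the following argument includes the endpoint.

Fix a square $S$ and $x\in\mathbb R^2$, and let $\varepsilon\le r\le1$. On $B(x,r)\times S$, the covariance of each component of $W^\varepsilon$ is at least
$$\frac1{2\pi}\log\frac1{|z-z'|+r}-C.$$
Up to an additive constant, it therefore dominates the covariance of the planar mollification $W(0,\cdot)_r$. Kahane's convexity inequality gives
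$$\mathbb E\big(r^{-2}\hat\mu_1(B(x,r)\times S)\big)^{1/2}\le C\,\mathbb E\Big(\int_Sr^{|a_1|^2/4\pi}e^{a_1\cdot W(0,\cdot)_r}dz\Big)^{1/2}.$$
The right side tends to $0$ as $r\to0$. For $|a_1|^2=8\pi$, the integral has bounded mean and tends to $0$ in probability by (F1). Larger charges follow by one more application of Kahane's inequality.

Let $\sigma$ be the restriction of $\hat\mu_1$ to a ball centered at $0$. By Fatou's lemma and Lebesgue differentiation, the projection of $\sigma$ onto the $x$-plane is almost surely singular. The law of $\sigma$ is rotation invariant. So, almost surely, its projection onto almost every two-plane is singular.

On the other hand, a compactly supported measure $\sigma'$ with $\iint|y-y'|^{-2}d\sigma'd\sigma'<\infty$ has an absolutely continuous projection onto almost every two-plane [Ma, Theorem 9.7]. Hence the restriction of $\sigma$ to any set on which its Newtonian potential is bounded must vanish. So $\sigma$ is carried by the set where this potential is infinite, which is polar.

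Consequently, every nonempty open set $O$ contains a compact polar set $P$ with $\hat\mu_1(P)>0$ and $\hat\mu_j(P)=0$ for $j\ne1$. Choose $\eta_k\in C_c^\infty(O;[0,1])$ equal to $1$ on $P$, with supports shrinking to $P$ and $\|\eta_k\|_{H^1}\to0$. If $v$ were a solution in $O$, testing with $\eta_k$ and letting $k\to\infty$ would give
$$a_1\int_Pe^{a_1\cdot v}\,d\hat\mu_1=0 .$$
This is impossible, since the integrand is positive. ∎
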